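\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{eg}[Thm]{Example}
\newtheorem{Rmk}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Faltings--Serre method in large dimension}
\author{Claude}
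\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two compatible systems of $n$-dimensional Galois representations of a number field are isomorphic once their Frobenius polynomials agree at the primes of norm up to $(2n\log\log\NN)^{O(n)}(\log\NN)^{\kappa}$, where $\NN$ measures the ramification. The classical Faltings--Serre bound is exponential in $n^2$. The exponent $\kappa$ is an absolute constant by the recent zero-free half-plane for Dedekind zeta functions, and it is $2$ under the Extended Riemann Hypothesis. Nothing is assumed about the images or about automorphy. We deduce this from an effective limit law for the factorization of Frobenius polynomials, whose error term saves a power of order $1/n$ instead of $1/n^2$. The proof replaces division fields by fields attached to at most three vectors.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ and $E$ be number fields with discriminants $D_K$ and $D_E$, and let $S$ be a finite set of rational primes. A prime ideal $\p$ of $\OO_K$ is called \emph{good} if it does not lie above $S$. Consider two compatible systems $\rho_1=(\rho_{1,\lambda})$ and $\rho_2=(\rho_{2,\lambda})$ of semisimple $G_K$-representations, with coefficients in $E$, unramified outside $S$ and of size at most $w$ (Definition \ref{Def-system}). Examples come from Tate modules of abelian varieties, and more generally from the cohomology of smooth projective varieties. We write $P_{1,\p},P_{2,\p}\in\OO_E[t]$ for their Frobenius polynomials and $n$ for the sum of their dimensions, and we put
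\[
\NN=|D_K|\Big(16\prod_{p\in S}p\Big)^{[K:\Q]},\qquad R=nw\log(16|D_E|).
\]
Fix a number $\theta\in[1/2,1)$ such that no Dedekind zeta function has a zero with real part greater than $\theta$, and put $\kappa=1/(1-\theta)$. Such a number exists by a theorem of Liu \cite[Theorem~17.1]{Liu}, which extends \cite{OAI}. The Extended Riemann Hypothesis (ERH) allows $\theta=1/2$ and $\kappa=2$. Our main result is the following.

\begin{Thm}\label{Thm1}
There is a constant $C$, depending only on $\theta$, with the following property. If $\rho_1$ and $\rho_2$ have the same dimension and $P_{1,\p}=P_{2,\p}$ for all good $\p$ with
\[
\Nm\p\leq (R\log\log\NN)^{Cn}(\log\NN)^{\kappa},
\]
then $\rho_{1,\lambda}\simeq\rho_{2,\lambda}$ for every $\lambda$.
\end{Thm}

\begin{Cor}\label{Cor-isogeny}
There is a constant $C'$, depending only on $\theta$, with the following property. Let $A_1$ and $A_2$ be abelian varieties of dimension $g$ over $K$, with good reduction at all good primes. If they are not isogenous over $K$, then their reductions are not isogenous at some good $\p$ with
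\[
\Nm\p\leq (2g\log\log\NN)^{C'g}(\log\NN)^{\kappa}.
\]
\end{Cor}

\begin{Rmk}
The papers \cite{Liu,OAI} are recent preprints. We use them only for the existence of $\theta$. A reader who does not wish to rely on them may assume ERH and take $\theta=1/2$ throughout. The bounds are new in that case too.
\end{Rmk}

Faltings \cite{Fal} shows that finitely many Frobenius traces determine a semisimple $\ell$-adic representation of given dimension and ramification. One has to meet every conjugacy class of a finite quotient of $G_K$, the deviation group, whose order is $\ell^{O(n^2)}$. Serre \cite{Ser85} and Livn\'e \cite{Liv} make this practical in dimension $2$. Greni\'e \cite{Gre} treats higher dimensions, and Duan \cite{Duan} refines Greni\'e's criterion in dimension $3$ to prove a case of a conjecture of van Geemen and Top. As \cite{Duan} makes clear, the obstacle in higher dimension is the degree of the fields involved. The same obstacle appears in the theoretical bounds. Serre \cite[\S8.3]{Ser81} bounds the least prime separating two elliptic curves under ERH. For abelian varieties of dimension $g$ the deviation group gives a bound exponential in $g^2$; see \cite{Ach05,MW}. A bound polynomial in $g$ follows from the Rankin--Selberg method \cite{GH,BFK}. However, that method needs the continuation and the Riemann hypothesis for motivic $L$-functions, and even the continuation is open for elliptic curves over a general number field. Table \ref{Table1} compares the three approaches.

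\begin{table}[ht]
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|c|c|}
\hline
Method & bound for $\Nm\p$ & $L$-functions used\\ \hline
Deviation group & $2^{O(g^2)}(\log\NN)^2$ & Dedekind zeta functions\\ \hline
Rankin--Selberg & $(2g)^{O(1)}(\log\NN)^2$ & motivic $L$-functions\\ \hline
Corollary \ref{Cor-isogeny} & $(2g\log\log\NN)^{O(g)}(\log\NN)^2$ & Dedekind zeta functions\\ \hline
\end{tabular}
\end{center}
\caption{Bounds under the Riemann hypothesis for the functions in the last column}\label{Table1}
\end{table}

\begin{Rmk}
For fixed $\varepsilon>0$, the bound in Corollary \ref{Cor-isogeny} is at most $(2g)^{O(g)}(\log\NN)^{\kappa+\varepsilon}$. We do not reach the polynomial dependence on $g$ that is expected. Appendix \ref{App} explains why an exponential dependence is the natural limit of Chebotarev estimates. Our constants are not small, and for the three dimensional representations of \cite{Duan} the explicit test sets found there are far better.
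\end{Rmk}

We obtain Theorem \ref{Thm1} from a statement about the factorization of Frobenius polynomials. Fix a function $h:\Z_{\geq0}^2\to[0,1]$ with $h(0,0)=0$. For monic polynomials $P_1,P_2\in E[t]$ put
\[
\omega_h(P_1,P_2)=\sum_f h(\ord_fP_1,\ord_fP_2),
\]
where $f$ runs over the monic irreducible polynomials of $E[t]$. Write $\omega_h(\p)=\omega_h(P_{1,\p},P_{2,\p})$. According to the choice of $h$, this counts the factors of one polynomial, or its repeated factors, or the common factors of the two, or the factors with different multiplicities. Put
\[
\mathcal E(x)=R^{11}(\log x)^5\Big(\frac{\log\NN}{x^{1-\theta}}\Big)^{\frac{1-\theta}{5n+1}}.
\]

\begin{Thm}\label{Thm2}
There is a real number $\overline\omega_h$, depending on $\rho_1$, $\rho_2$ and $h$, such that for all $x\geq(\log\NN)^{\kappa}$ we have
\[
\frac1x\sum_{\Nm\p\leq x}\omega_h(\p)\log\Nm\p=\overline\omega_h+O(\mathcal E(x)).
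\]
The sum is over good primes, and the implied constant depends only on $\theta$.
\end{Thm}

\begin{Cor}\label{Cor-saving}
Let $x\geq(\log\NN)^\kappa$.
\begin{enumerate}
\item[(a)] Take $\rho_2=0$. If $P_{1,\p}$ is irreducible over $E$ for a set of primes of density one, then it is reducible for only $O(x\,\mathcal E(x))$ good primes of norm at most $x$.
\item[(b)] If $P_{1,\p}$ and $P_{2,\p}$ are coprime for a set of primes of density one, then they have a common factor for only $O(x\,\mathcal E(x))$ good primes of norm at most $x$.
\end{enumerate}
\end{Cor}

\begin{Rmk}
The hypothesis of (a) holds for an abelian variety of dimension $g$ whose adelic Galois image is open in $\mathrm{GSp}_{2g}(\widehat\Z)$; see \cite{Cha,Zyw}. Under ERH, the number of good primes of norm at most $x$ at which its reduction is not simple is therefore
\[
\ll g^{11}(\log\NN)^{\frac1{20g+2}}\,x^{1-\frac1{40g+4}}(\log x)^5,
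\]
with an absolute implied constant. The large sieve bounds of Achter \cite{Ach12} and Zywina \cite[Proposition~9.1]{Zyw} save a power of $x$ of order $1/g^2$ in this situation, and their constants depend on the abelian variety through an open image theorem.
\end{Rmk}

The main step is a theorem about finite groups. To state it we need one more notion. Let $G$ be a finite group with uniform probability measure $\nu$. A \emph{normal coset} is a set $\sigma U$, where $U$ is a subgroup of $G$ and $\sigma\in G$ normalizes $U$. Its \emph{index} is $[G:U]$. A nonnegative measure $\mu$ on $G$ is \emph{$(M,\epsilon)$-uniform} if
\[
|\mu(X)-\nu(X)|\leq\epsilon\,\nu(X)
\]
for every normal coset $X$ of index at most $M$. For monic polynomials $P_1,P_2\in\F_\ell[t]$ put
\[
\Phi_h(P_1,P_2)=\sum_{a\in\F_\ell}h(\ord_{t-a}P_1,\ord_{t-a}P_2).
\]
If $\sigma$ is a pair of matrices over $\F_\ell$, then $\Phi_h(\sigma)$ denotes the value of $\Phi_h$ at their characteristic polynomials.

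\begin{Thm}\label{Thm3}
Let $V=V_1\oplus V_2$ be an $\F_\ell$-vector space of dimension $n\geq 1$, and let $G$ be a subgroup of $\GL(V_1)\times\GL(V_2)$ acting semisimply on $V$. If $\mu$ is $(\ell^{5n},\epsilon)$-uniform, then
\[
|\mu(\Phi_h)-\nu(\Phi_h)|\leq 2n\epsilon+\frac{44n^6}{\ell}.
\]
\end{Thm}

Thus the eigenvalues in $\F_\ell$, with their multiplicities, are controlled by subgroups of index at most $|V|^5$, although $\log|G|$ may be of order $n^2\log\ell$. The reason is that an eigenvalue is witnessed by an eigenvector, and a vector has a small orbit. A plain count of eigenvectors does not work, since it can be dominated by rare elements with large eigenspaces. We correct it by a weight taken from the generic element of the coset that the eigenvector defines.

Several ingredients come from earlier work. Passing to subquotients in the Chebotarev theorem goes back to Serre \cite{Ser81} and Murty, Murty and Saradha \cite{MMS}. The use of test functions of low complexity was developed by Bella\"iche \cite{Bel}. Counting irreducible factors by averaging the number of roots over primes is the method of Weinberger \cite{Wei}, and Breuillard and Varj\'u \cite{BV} exchange this average with an average over polynomials. The use of auxiliary primes $\ell$ of logarithmic size is from \cite[\S8.3]{Ser81}. The algebraic envelope of Section \ref{Sec-groups} is that of Nori \cite{Nor}.

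The paper is arranged as follows. Sections \ref{Sec-systems}, \ref{Sec-primes} and \ref{Sec-groups} contain what we need about compatible systems, prime ideals and linear groups. Theorem \ref{Thm3} is proved in Section \ref{Sec-eigen}. In Section \ref{Sec-proof} we compare an average over $\p$ with an average over $\lambda$, repeat the comparison at all larger scales to get Theorem \ref{Thm2}, and deduce Theorem \ref{Thm1} and the corollaries.

\subsection*{Notations}
\begin{itemize}
\item $p$ and $\ell$ are rational primes. For a number field $F$, we write $\OO_F$, $D_F$ and $G_F$ for its ring of integers, discriminant and absolute Galois group. The absolute norm is $\Nm$.
\item $\p$ is a prime of $K$, with arithmetic Frobenius $F_\p$. Sums over $\p$ are over good primes unless stated otherwise. $\lambda$ is a prime of $E$, with residue characteristic $\ell$.
\item $\mu(\phi)$ is the integral of a function $\phi$ with respect to a measure $\mu$, and $1_X$ is the indicator function of $X$.
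\item $z(x)=x^{1-\theta}/\log\NN$.
\item Implied constants depend only on $\theta$. We freely use the inequalities $[K:\Q]\leq\log\NN$ and $\log\log\NN>1$, and Minkowski's bound $[E:\Q]\ll\log(16|D_E|)$.
\end{itemize}

\section{Background of compatible systems}\label{Sec-systems}

\begin{Def}\label{Def-system}
Let $w\geq1$. A \emph{compatible system} of dimension $r$, with coefficients in $E$, unramified outside $S$ and of size at most $w$, consists of a continuous semisimple representation $\rho_\lambda:G_K\to\GL_r(\overline{E_\lambda})$ for each finite prime $\lambda$ of $E$, and a monic polynomial $P_\p\in\OO_E[t]$ for each good $\p$, such that:
\begin{enumerate}
\item if $\p$ is good and $\p\nmid\ell$, then $\rho_\lambda$ is unramified at $\p$ and $\rho_\lambda(F_\p)$ has characteristic polynomial $P_\p$;
\item under every embedding $E\to\mathbb C$, all roots of $P_\p$ have absolute value at most $(\Nm\p)^w$.
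\end{enumerate}
We allow $r=0$, in which case $P_\p=1$. For a pair of systems we always assume $n\geq1$.
\end{Def}

\begin{eg}
The rational Tate modules of an abelian variety of dimension $g$ form a compatible system with $r=2g$, $E=\Q$ and $w=1$. They are semisimple by \cite{Fal}. If $X$ is smooth and projective of relative dimension $d\geq1$ over $\OO_K[1/S]$, then by \cite{Del} the semisimplified duals of $H^i(X_{\overline K},\Q_\ell)$ form a compatible system with $E=\Q$ and $w=d$. So Theorem \ref{Thm1}, applied in each degree $i$, also bounds the first prime at which two such varieties have different zeta functions.
\end{eg}

\begin{Lem}\label{Lem-reduction}
Let $(\rho_\lambda)$ be a compatible system of dimension $r$, and let $\lambda$ have prime norm $\ell$. There is a semisimple representation $\overline\rho_\lambda:G_K\to\GL_r(\F_\ell)$ which is unramified at every good $\p\nmid\ell$ and has Frobenius polynomial $P_\p\bmod\lambda$ there.
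\end{Lem}

\begin{proof}
Take the semisimplified reduction of a stable lattice. By the Chebotarev density theorem all its characteristic polynomials lie in $\F_\ell[t]$. It is therefore realizable over $\F_\ell$, by \cite[Lemme~6.13]{DS}.
\end{proof}

We will also use the following theorem of Rajan.

\begin{Prop}[{\cite[Theorem~1]{Raj}}]\label{Prop-Rajan}
Consider two semisimple $r$-dimensional $\ell$-adic representations of $G_K$, unramified outside a finite set. If their Frobenius traces agree on a set of primes of upper density greater than $1-1/(2r^2)$, then they are isomorphic.
\end{Prop}

\section{Effective prime ideal theorems}\label{Sec-primes}

All analytic information enters through the following standard estimate. Let $\chi$ be a primitive Hecke character of finite order of a number field $F$, with conductor $\mathfrak f_\chi$. Put $A_\chi=|D_F|\Nm\mathfrak f_\chi$, and let $\psi(x,\chi)$ be the sum of the Dirichlet coefficients of $-L'(s,\chi)/L(s,\chi)$ up to $x$. Let $\delta_\chi$ be $1$ if $\chi$ is trivial and $0$ otherwise.

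\begin{Prop}\label{Prop-PNT}
For $x\geq2$ we have
\[
\psi(x,\chi)=\delta_\chi x+O\big(x^\theta\log x\,(\log A_\chi+[F:\Q]\log x)\big).
\]
\end{Prop}

\begin{proof}
The function $L(s,\chi)$ is a factor of the Dedekind zeta function of a cyclic extension of $F$, and the other factors have no poles away from $s=1$. With the functional equation, this shows that every nontrivial zero $s_0$ has $1-\theta\leq\operatorname{Re}s_0\leq\theta$. The explicit formula truncated at height $x$ reads
\[
\psi(x,\chi)=\delta_\chi x-\sum_{|\operatorname{Im}s_0|\leq x}\frac{x^{s_0}-1}{s_0}+O\big(\log x\,(\log A_\chi+[F:\Q]\log x)\big).
\]
The number of zeros with $|\operatorname{Im}s_0-T|\leq1$ is $O(\log A_\chi+[F:\Q]\log(|T|+2))$. For both facts see \cite[Chapter~5]{IK} or \cite{LO}. Summing over unit intervals gives the result.
\end{proof}

In any number field $F$, the total of $\log\Nm\mathfrak q$ over the primes $\mathfrak q$ above $p$ is at most $[F:\Q]\log p$. So proper prime powers, and primes whose norm is not prime, contribute $O([F:\Q]\sqrt x\log x)$ to $\psi(x,\chi)$. The primes of $K$ above $S$ have total logarithmic norm at most $\log\NN$. In particular,
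\begin{equation}\label{eq-mass}
\frac1x\sum_{\Nm\p\leq x}\log\Nm\p=1+O\Big(\frac{(\log x)^2}{z(x)}\Big)\qquad(x\geq2).
\end{equation}

\subsection{Frobenius elements in normal cosets}
Let $L/K$ be a Galois extension with group $G\subset\GL_n(\F_\ell)$, unramified at all good $\p\nmid\ell$. Let $u_\p$ be the uniform probability measure on the conjugacy class of $F_\p$ in $G$, and put
\[
\mu_x=\frac1x\sum_{\Nm\p\leq x,\ \p\nmid\ell}(\log\Nm\p)\,u_\p.
\]

\begin{Prop}\label{Prop-uniform}
For $x\geq\ell$ and $M\geq1$, the measure $\mu_x$ is $(M,\epsilon)$-uniform with
\[
\epsilon\ll\frac{Mn^2(\log x)^2}{z(x)}.
\]
\end{Prop}

\begin{proof}
Let $X=\sigma U$ be a normal coset and put $H=\langle\sigma,U\rangle$. Then $U$ is normal in $H$ and $H/U$ is cyclic. Expand $1_X$ in the characters $\chi$ of $H/U$, extended by zero to $G$. Since $\mu_x$ is invariant under conjugation, we get
\begin{equation}\label{eq-induce}
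\mu_x(X)=\nu(X)\sum_\chi\overline{\chi(\sigma)}\,\mu_x(\Ind_H^G\chi).
\end{equation}
Regard $\chi$ as a primitive Hecke character of $F=L^H$. Then $L(s,\chi)$ is the Artin $L$-function of $\Ind_H^G\chi$. So $\psi(x,\chi)$ is a sum of terms $c(\p^k)\log\Nm\p$ over all prime powers of $K$ of norm at most $x$. Here $|c(\p^k)|\leq[G:H]$, and $c(\p)=(\Ind_H^G\chi)(F_\p)$ when $\p$ is unramified in $L$. Removing the proper powers and the primes above $S\cup\{\ell\}$ gives
\[
x\,\mu_x(\Ind_H^G\chi)=\psi(x,\chi)+O\big([G:H]\sqrt x\,\log x\,\log\NN\big).
\]
Put $F'=L^U$. By the conductor-discriminant formula, $\sum_\chi\log A_\chi=\log|D_{F'}|$. Hence \eqref{eq-induce} and Proposition \ref{Prop-PNT} give
\[
\Big|\frac{\mu_x(X)}{\nu(X)}-1\Big|\ll x^{\theta-1}\log x\,\big(\log|D_{F'}|+[G:U]\log x\,\log\NN\big).
\]
Finally, the discriminant bound \cite[Proposition~5]{Ser81} for the Galois extension $L/K$ gives
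\[
\frac{\log|D_{F'}|}{[G:U]}\leq\frac{\log|D_L|}{|G|}\leq\log|D_K|+[K:\Q]\Big(\sum_{p\in S}\log p+\log\ell+\log|G|\Big).
\]
This is $O(n^2\log x\,\log\NN)$, because $|G|\leq\ell^{n^2}$ and $\ell\leq x$.
\end{proof}

\subsection{Roots and irreducible factors}
Let $\Lambda(y)$ be the set of primes $\lambda$ of $E$ whose norm is a prime number $\ell\in(y,2y]$. For monic $P_1,P_2\in\OO_E[t]$ we write $\Phi_{h,\lambda}(P_1,P_2)$ for the value of $\Phi_h$ at their reductions modulo $\lambda$.

\begin{Prop}\label{Prop-roots}
Let $P_1,P_2\in\OO_E[t]$ be monic with $\deg P_1P_2=n$. Suppose that their roots have absolute value at most $B\geq2$ under every embedding $E\to\mathbb C$. Then for $y\geq2$,
\[
\frac1y\sum_{\lambda\in\Lambda(y)}\Phi_{h,\lambda}(P_1,P_2)\log\ell=\omega_h(P_1,P_2)+O\big(n^3\log(16|D_E|)\,\log B\,(\log y)^2y^{\theta-1}\big).
\]
\end{Prop}

\begin{proof}
Let $f_1,\dots,f_k\in\OO_E[t]$ be the distinct monic irreducible factors of $P_1P_2$. Put $h_j=h(\ord_{f_j}P_1,\ord_{f_j}P_2)$ and $E_j=E[t]/(f_j)$. The discriminant $\Delta$ of $f_1\cdots f_k$ is nonzero, and
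\[
\log|\Nm\Delta|\leq[E:\Q]\,n^2\log(2B),\qquad\sum_j\log|D_{E_j}|\leq n\log|D_E|+\log|\Nm\Delta|.
\]
Let $r_j(\lambda)$ be the number of primes of $E_j$ above $\lambda$ with norm $\ell$. If $\lambda\nmid\Delta$, then the reductions of the $f_j$ are separable and pairwise coprime, and $r_j(\lambda)$ is the number of roots of $f_j$ modulo $\lambda$. In that case
\[
\Phi_{h,\lambda}(P_1,P_2)=\sum_jh_jr_j(\lambda).
\]
Both sides always lie in $[0,n]$. So using this identity for every $\lambda$ changes the weighted sum by at most $n\log|\Nm\Delta|$. The sum of $r_j(\lambda)\log\ell$ over $\Lambda(y)$ counts the primes of $E_j$ of prime norm in $(y,2y]$ with logarithmic weight. By Proposition \ref{Prop-PNT} it equals
\[
y+O\big(y^\theta\log y\,(\log|D_{E_j}|+[E_j:\Q]\log y)\big).
\]
Multiply by $h_j$, sum over $j$, and use $\sum_jh_j=\omega_h(P_1,P_2)$.
\end{proof}

\section{Background of linear groups over $\F_\ell$}\label{Sec-groups}

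In this section $V$ is an $\F_\ell$-vector space of dimension $n\geq1$, with $\ell>n$, and $\overline V=V\otimes\overline\F_\ell$. We need estimates that are useful as soon as $\ell$ exceeds a fixed power of $n$. For this reason we give direct proofs, rather than quote results that hold for $\ell$ sufficiently large.

For a subgroup $G\subset\GL(V)$, let $G^+$ be the subgroup generated by the unipotent elements of $G$. For a subspace $W\subset V$, let $G_W$ be the pointwise stabilizer of $W$ in $G$, and put
\[
U_W=(G_W)^+.
\]
Then $U_W\subset G^+$, and $U_{W'}\subset U_W$ when $W\subset W'$.

\begin{Lem}\label{Lem-index}
If $\sigma\in G$ and $\sigma W=W$, then $\sigma U_W$ is a normal coset of index at most $\ell^{\,n(\dim W+2)}$. All its elements act on $W$ as $\sigma$ does.
\end{Lem}

\begin{proof}
The element $\sigma$ normalizes $G_W$, and hence $U_W$. The last assertion is clear, and so is the bound $[G:G_W]\leq\ell^{\,n\dim W}$. Let $P$ be a Sylow $\ell$-subgroup of $G_W$. It lies in $U_W$, so the Frattini argument gives $G_W=U_WN_{G_W}(P)$. By the Schur--Zassenhaus theorem, $N_{G_W}(P)=PB$ with $B$ a subgroup of order prime to $\ell$. Hence $[G_W:U_W]\leq|B|$.

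A theorem of P\'alfy and Pyber \cite{PP}, which uses the classification of finite simple groups, says that a group of automorphisms of a nontrivial finite group $\Gamma$, of order prime to $|\Gamma|$, has order less than $|\Gamma|^2$. Taking $\Gamma=V$, we get $|B|<\ell^{2n}$.
\end{proof}

For a unipotent $u\in\GL(V)$ and $t\in\overline\F_\ell$, put $u^t=\sum_{j<n}\binom tj(u-1)^j$. This is a one-parameter subgroup whose entries are polynomials in $t$ of degree less than $n$. Let $U\subset\GL(V)$ be generated by unipotent elements. Its \emph{envelope} $\mathbf U$ is the smallest closed subgroup of $\GL(\overline V)$ containing $u^t$ for all unipotent $u\in U$ and all $t$. It contains $U$.

\begin{Lem}\label{Lem-zeros}
The envelope $\mathbf U$ is connected. Let $\sigma\in\GL(V)$, and let $f$ be a polynomial of degree at most $D$ on $\operatorname{End}(\overline V)$ which is not identically zero on $\sigma\mathbf U$. Then $f$ vanishes on a proportion at most $n^3D/\ell$ of $\sigma U$.
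\end{Lem}

\begin{proof}
Given unipotent elements $u_1,\dots,u_k$ of $U$, put $\pi(t)=u_1^{t_1}\cdots u_k^{t_k}$, and let $Y$ be the closure of the image of $\pi$ in $\GL(\overline V)$. It is irreducible and contains $1$. Start with $k=0$, and append a further unipotent element as long as this can increase $\dim Y$. The process stops with $k\leq n^2$. At that point $Yu^t\subset Y$ for all unipotent $u\in U$ and all $t$. Hence $Y=\mathbf U$, and $\mathbf U$ is connected.

For each $\tau\in\sigma U$, the image of $t\mapsto\tau\pi(t)$ is dense in $\sigma\mathbf U$. So $f(\tau\pi(t))$ is a nonzero polynomial in $t$, of degree at most $n^3D$. By the Schwartz--Zippel lemma it vanishes on a proportion at most $n^3D/\ell$ of $\F_\ell^k$. Now let $\tau\in\sigma U$ and $t\in\F_\ell^k$ be independent and uniform. Since $\pi(t)\in U$, the product $\tau\pi(t)$ is uniform on $\sigma U$. The bound follows.
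\end{proof}

\begin{Lem}\label{Lem-ss}
Suppose that $G\subset\GL(V)$ acts semisimply. For every coset $Y$ of $G^+$ in $G$ there is a polynomial $f_Y$ of degree at most $n^2$ on $\operatorname{End}(\overline V)$ such that:
\begin{enumerate}
\item $f_Y$ vanishes on a proportion at most $n^5/\ell$ of $Y$;
\item every $\sigma\in Y$ with $f_Y(\sigma)\neq0$ is semisimple.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $\mathbf S$ be the envelope of $G^+$. The normal subgroup $G^+$ acts semisimply on $V$ by Clifford's theorem, and therefore also on $\overline V$. As $u^t$ is a polynomial in $u$, the groups $G^+$ and $\mathbf S$ have the same invariant subspaces. So the connected group $\mathbf S$ is reductive.

Write $Y=\gamma G^+$. The unipotent part of $\gamma$ is a power of $\gamma$ and lies in $G^+$, so we may take $\gamma$ semisimple. It normalizes $\mathbf S$. Let $\mathbf Z$ be the identity component of its centralizer in $\mathbf S$. Then $\mathbf Z$ is reductive \cite[Corollary~9.4]{Ste}, and its Lie algebra is the fixed space of $\operatorname{Ad}\gamma$ on $\operatorname{Lie}\mathbf S$ \cite[\S9.1]{Bor}. Consider the morphism
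\[
\mathbf S\times\mathbf Z\to\gamma\mathbf S,\qquad(s,c)\mapsto s\gamma cs^{-1}.
\]
After left translation by $\gamma^{-1}$, its differential at $(1,1)$ is $(\xi,\eta)\mapsto(\operatorname{Ad}\gamma^{-1}-1)\xi+\eta$. This is surjective because $\operatorname{Ad}\gamma$ is semisimple, so the morphism is dominant. Semisimple elements $c$ are dense in $\mathbf Z$, and $\gamma c$ is semisimple for such $c$. Hence semisimple elements are dense in $\gamma\mathbf S$.

Let $r$ be the largest number of distinct eigenvalues of an element of $\gamma\mathbf S$. The condition that $1,\sigma,\dots,\sigma^r$ are linearly dependent is closed, and it holds for the semisimple elements of $\gamma\mathbf S$. So it holds on all of $\gamma\mathbf S$. An element of $\gamma\mathbf S$ with $r$ distinct eigenvalues therefore has squarefree minimal polynomial, and is semisimple.

Now put
\[
f_Y(\sigma)=\det\big(\tr\sigma^{i+j}\big)_{0\leq i,j<r},
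\]
a polynomial of degree at most $r(r-1)$. It vanishes if $\sigma$ has fewer than $r$ distinct eigenvalues. If $\sigma$ has exactly $r$ distinct eigenvalues $a_i$, with multiplicities $m_i$, then $f_Y(\sigma)=\prod_im_i\prod_{i<j}(a_i-a_j)^2$. This is nonzero since $\ell>n$. This proves (2), and (1) follows from Lemma \ref{Lem-zeros}.
\end{proof}

\section{Eigenvectors and proof of Theorem \ref{Thm3}}\label{Sec-eigen}

Let $V$, $G$ and $\mu$ be as in Theorem \ref{Thm3}. We have $0\leq\Phi_h\leq n$, and $\mu(G)\leq1+\epsilon$ because $G$ is a normal coset. So $|\mu(\Phi_h)-\nu(\Phi_h)|\leq n(1+\epsilon)$. This proves the theorem if $\epsilon\geq1$ or $\ell<8n^5$. For the rest of this section we assume that
\[
\epsilon\leq1,\qquad\delta:=\frac{2n^5}{\ell}\leq\frac14.
\]
In particular, $\mu(X)\leq2\nu(X)$ for every normal coset $X$ of index at most $\ell^{5n}$.

Fix $a\in\F_\ell$. For $\sigma\in G$ put
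\[
\alpha_i(\sigma)=\dim\ker(\sigma-a\mid V_i),\qquad\alpha(\sigma)=\alpha_1(\sigma)+\alpha_2(\sigma),\qquad\beta(\sigma)=\dim\ker\big((\sigma-a)^2\mid V\big).
\]
For a nonempty set $X\subset G$, we write $\alpha_i(X)$, $\alpha(X)$ and $\beta(X)$ for the minima of these functions on $X$. The value of $a$ will be clear from the context.

\begin{Lem}\label{Lem-generic}
Let $X$ be a coset of some $U_W$. Each of the functions $\alpha_1$, $\alpha_2$, $\alpha$ and $\beta$ exceeds its minimum on a proportion at most $\delta$ of $X$.
\end{Lem}

\begin{proof}
Each function is the corank of a matrix of size at most $n$ whose entries have degree at most $2$ in $\sigma$. At a point of $X$ where the corank is minimal, choose a nonzero minor of largest size. It has degree at most $2n$, and it vanishes wherever the corank is larger. By Lemma \ref{Lem-zeros} this happens on a proportion at most $2n^4/\ell\leq\delta$ of $X$.
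\end{proof}

\subsection{Jumps of the corank}
The next proposition transfers Lemma \ref{Lem-generic} from $\nu$ to $\mu$. It is the central point of the paper.

\begin{Prop}\label{Prop-jump}
Let $v\in V$ be nonzero, and let $X$ be a coset of $U_{\langle v\rangle}$ whose elements send $v$ to $av$. Put $J=\{\sigma\in X:\beta(\sigma)>\beta(X)\}$. Then $\mu(J)\leq8\delta\,\nu(X)$.
\end{Prop}

\begin{proof}
For $\sigma\in X$ and $u\in\ker(\sigma-a)^2$, including $u=0$, put
\[
W=\langle v,\,u,\,(\sigma-a)u\rangle,\qquad X(\sigma,u)=\sigma U_W.
\]
The space $W$ is $\sigma$-stable of dimension at most $3$. By Lemma \ref{Lem-index}, $X(\sigma,u)$ is a normal coset of index at most $\ell^{5n}$, and it is contained in $X$. Every $\tau\in X(\sigma,u)$ agrees with $\sigma$ on $W$, so that $(\tau-a)^2u=0$ and $X(\tau,u)=X(\sigma,u)$. Thus, for fixed $u$, these cosets partition the set $\{\sigma\in X:(\sigma-a)^2u=0\}$.

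Let $\mathcal P$ be the set of all pairs $(u,X')$ in which $X'$ is of the form $X(\sigma,u)$. Each $\sigma\in X$ belongs to $X'$ for exactly $\ell^{\beta(\sigma)}$ of these pairs. Define two nonnegative functions on $G$ by
\[
\phi_0=\sum_{\substack{(u,X')\in\mathcal P\\ \beta(X')=\beta(X)}}\ell^{-\beta(X')}1_{X'},\qquad
\phi_1=\sum_{\substack{(u,X')\in\mathcal P\\ \beta(X')>\beta(X)}}\ell^{-\beta(X')}1_{X'}.
\]
We claim that
\begin{equation}\label{eq-majorant}
1_J\leq\ell^{-1}\phi_0+\phi_1.
\end{equation}
Let $\sigma\in J$, and let $(u,X')$ be a pair with $\sigma\in X'$. If $\beta(X')=\beta(X)$, the pair contributes $\ell^{-\beta(X)-1}\geq\ell^{-\beta(\sigma)}$ to the right side. Otherwise it contributes $\ell^{-\beta(X')}\geq\ell^{-\beta(\sigma)}$. There are $\ell^{\beta(\sigma)}$ such pairs, so \eqref{eq-majorant} holds.

Next we bound the means for $\nu$. Let $X'_{\min}$ be the set of $\sigma\in X'$ with $\beta(\sigma)=\beta(X')$. By Lemma \ref{Lem-generic} we have $\nu(X')\leq2\nu(X'_{\min})$. A given $\sigma$ belongs to $X'_{\min}$ for at most $\ell^{\beta(\sigma)}$ pairs, and each of them has weight exactly $\ell^{-\beta(\sigma)}$. For the pairs occurring in $\phi_1$ we also have $X'\subset J$. Therefore
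\[
\nu(\phi_0)\leq2\nu(X),\qquad\nu(\phi_1)\leq2\nu(J)\leq2\delta\,\nu(X),
\]
where the last step is Lemma \ref{Lem-generic} for $X$.

The functions $\phi_0$ and $\phi_1$ are nonnegative combinations of indicator functions of normal cosets of index at most $\ell^{5n}$. Hence $\mu(\phi_i)\leq2\nu(\phi_i)$. By \eqref{eq-majorant}, we get $\mu(J)\leq4(\ell^{-1}+\delta)\nu(X)\leq8\delta\,\nu(X)$.
\end{proof}

\subsection{Proof of Theorem \ref{Thm3}}
Let $\mathcal T$ be the set of triples $c=(a,v,X)$, where $a\in\F_\ell$, the vector $v\in V$ is nonzero, and $X$ is a coset of $U_{\langle v\rangle}$ whose elements send $v$ to $av$. Such an $X$ is a normal coset of index at most $\ell^{3n}$. For $c\in\mathcal T$, the functions $\alpha_i$, $\alpha$ and $\beta$ are taken with respect to its first entry $a$. For $\sigma\in X$, let $m_i(\sigma)$ be the multiplicity of $a$ as a root of the characteristic polynomial of $\sigma$ on $V_i$, and put
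\[
\phi_c(\sigma)=\frac{h(m_1(\sigma),m_2(\sigma))}{\ell^{\alpha(\sigma)}-1},\qquad q_c=\frac1{\ell^{\alpha(X)}-1}.
\]
Extend $\phi_c$ by zero outside $X$, so that $0\leq\phi_c\leq q_c1_X$. An eigenvalue $a$ of $\sigma$ has $\ell^{\alpha(\sigma)}-1$ eigenvectors, and each of them gives exactly one triple with $\sigma\in X$. Hence
\begin{equation}\label{eq-decomp}
\Phi_h=\sum_{c\in\mathcal T}\phi_c.
\end{equation}

\emph{Step 1. The total weight.} For every subset $Z\subset G$ we have
\begin{equation}\label{eq-weight}
\sum_{c\in\mathcal T,\ X\subset Z}q_c\,\nu(X)\leq2n\,\nu(Z).
\end{equation}
Indeed, by Lemma \ref{Lem-generic} we may replace $X$ by its subset where $\alpha(\sigma)=\alpha(X)$, at the cost of a factor $2$. After this replacement, a given $\sigma\in Z$ receives total weight at most $1$ from each of its eigenvalues in $\F_\ell$. It has at most $n$ of them.

\emph{Step 2. Bad triples.} From now on let $Z$ be the union, over all cosets $Y$ of $G^+$, of the sets $\{\sigma\in Y:f_Y(\sigma)=0\}$ from Lemma \ref{Lem-ss}. Then $\nu(Z)\leq\delta$, and all elements of $G\setminus Z$ are semisimple. Call $c$ \emph{bad} if $X\subset Z$. By \eqref{eq-weight}, the bad triples contribute between $0$ and $2n\delta$ to $\nu(\Phi_h)$, and between $0$ and $4n\delta$ to $\mu(\Phi_h)$. So they contribute at most $4n\delta$ to $|\mu(\Phi_h)-\nu(\Phi_h)|$.

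\emph{Step 3. The other triples.} Suppose that $c$ is not bad. The coset $X$ lies in a single coset $Y$ of $G^+$, and $f_Y$ is not identically zero on $X$. By Lemma \ref{Lem-zeros}, it vanishes on a proportion at most $\delta$ of $X$. Since $3\delta<1$, Lemma \ref{Lem-generic} now provides a semisimple $\sigma_0\in X$ at which both $\alpha_1$ and $\alpha_2$ are minimal. For every $\sigma\in X$ we then have
\begin{equation}\label{eq-chain}
\beta(\sigma)\geq\alpha(\sigma)\geq\alpha_1(X)+\alpha_2(X)=\alpha(\sigma_0)=\beta(\sigma_0).
\end{equation}
In particular $\beta(X)=\beta(\sigma_0)$.

Let $J\subset X$ be as in Proposition \ref{Prop-jump}, and let $\sigma\in X\setminus J$. Then equality holds throughout \eqref{eq-chain}. The first equality shows that the generalized eigenspace of $\sigma$ for $a$ is its eigenspace, so $m_i(\sigma)=\alpha_i(\sigma)$. The second shows that $\alpha_i(\sigma)=\alpha_i(X)$. Thus $\phi_c$ is constant on $X\setminus J$. By uniformity, Proposition \ref{Prop-jump} and Lemma \ref{Lem-generic},
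\[
|\mu(\phi_c)-\nu(\phi_c)|\leq q_c\big(|\mu(X)-\nu(X)|+\mu(J)+\nu(J)\big)\leq(\epsilon+9\delta)\,q_c\,\nu(X).
\]

Sum this over the triples that are not bad, using \eqref{eq-weight} for the whole group. With \eqref{eq-decomp} and Step 2 we obtain
\[
|\mu(\Phi_h)-\nu(\Phi_h)|\leq2n(\epsilon+9\delta)+4n\delta=2n\epsilon+\frac{44n^6}{\ell}.
\]
This proves Theorem \ref{Thm3}.\qed

\section{Proof of Theorem \ref{Thm1}}\label{Sec-proof}

We return to the compatible systems $\rho_1$ and $\rho_2$. For $\lambda$ of prime norm $\ell$, let $G_\lambda$ be the image of the representation $\overline\rho_{1,\lambda}\oplus\overline\rho_{2,\lambda}$ given by Lemma \ref{Lem-reduction}, and let $\nu_\lambda$ be its uniform probability measure. Put
\[
\Omega(x)=\frac1x\sum_{\Nm\p\leq x}\omega_h(\p)\log\Nm\p,\qquad
\Psi(y)=\frac1y\sum_{\lambda\in\Lambda(y)}\nu_\lambda(\Phi_h)\log\ell.
\]
We never compute $\Psi(y)$, which is why no information about the groups $G_\lambda$ is needed. We only use that it does not depend on $x$.

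\subsection{Comparison of the two averages}
Put $y_0(x)=\frac12z(x)^{1/(5n+1)}$.

\begin{Prop}\label{Prop-compare}
If $2\leq y\leq y_0(x)$, then $|\Omega(x)-\Psi(y)|\ll R^6(\log x)^5y^{\theta-1}$.
\end{Prop}

\begin{proof}
The hypothesis gives $(2y)^{5n+1}\leq z(x)\leq x$. We evaluate in two ways the double sum
\[
\Sigma=\frac1{xy}\sum_{\Nm\p\leq x}\ \sum_{\lambda\in\Lambda(y)}\Phi_{h,\lambda}(P_{1,\p},P_{2,\p})\,\log\Nm\p\,\log\ell.
\]

First sum over $\lambda$, using Proposition \ref{Prop-roots} with $B=x^w$. By \eqref{eq-mass} we have $x^{-1}\sum_{\Nm\p\leq x}\log\Nm\p\ll(\log x)^2$. Hence
\[
\Sigma=\Omega(x)+O\big(R^3(\log x)^5y^{\theta-1}\big).
\]

Now fix $\lambda\in\Lambda(y)$ and sum over $\p$ first. Let $\mu_x$ be the measure of Proposition \ref{Prop-uniform} on $G_\lambda$. Since $\ell\leq2y\leq x$ and $\ell^{5n}\leq z(x)/y$, it is $(\ell^{5n},\epsilon)$-uniform with $\epsilon\ll n^2(\log x)^2/y$. By compatibility,
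\[
\frac1x\sum_{\Nm\p\leq x}\Phi_{h,\lambda}(P_{1,\p},P_{2,\p})\log\Nm\p=\mu_x(\Phi_h)+O\Big(\frac{n[K:\Q]\log\ell}x\Big),
\]
where the error comes from the primes above $\ell$. This error is $O(n\log x/y)$, because $[K:\Q]/x\leq1/z(x)$. By Theorem \ref{Thm3}, the right side is therefore $\nu_\lambda(\Phi_h)+O(n^6(\log x)^2/y)$. As $y^{-1}\sum_{\lambda\in\Lambda(y)}\log\ell\ll[E:\Q]$, we get
\[
\Sigma=\Psi(y)+O\big(R^6(\log x)^2/y\big).
\]
Comparing the two expressions for $\Sigma$ proves the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{Thm2}}
Fix $x$ with $y_0(x)\geq2$. For $j\geq0$ put $x_j=2^{j\kappa(5n+1)}x$, so that $y_0(x_j)=2^jy_0(x)$. Let $x'\in[x_j,x_{j+1}]$. Proposition \ref{Prop-compare} applies to both $x_j$ and $x'$ with the same value $y=2^jy_0(x)$. Since $\log x_{j+1}\ll(j+1)n\log x$ and $n\leq R$, it gives
\[
|\Omega(x')-\Omega(x_j)|\ll R^{11}(\log x)^5\,y_0(x)^{\theta-1}\,(j+1)^5\,2^{-j(1-\theta)}.
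\]
The right side is summable over $j$. So $\Omega(x')$ tends to a limit $\overline\omega_h$ as $x'\to\infty$, and
\[
|\Omega(x)-\overline\omega_h|\ll R^{11}(\log x)^5\,y_0(x)^{\theta-1}\ll\mathcal E(x).
\]

It remains to treat those $x\geq(\log\NN)^\kappa$ for which $y_0(x)<2$. For them $z(x)\geq1$ and $\mathcal E(x)\gg R^{11}(\log x)^5$. Since $0\leq\omega_h(\p)\leq n$, the estimate \eqref{eq-mass} gives $0\leq\overline\omega_h\leq n$ and $0\leq\Omega(x)\ll n(\log x)^2$. So the theorem holds in this range as well.\qed

\subsection{Proof of Theorem \ref{Thm1} and of the corollaries}

\begin{proof}[Proof of Theorem \ref{Thm1}]
Take $h(m_1,m_2)=1$ if $m_1\neq m_2$, and $h(m_1,m_2)=0$ otherwise. Then $\omega_h(\p)$ is a nonnegative integer, which vanishes exactly when $P_{1,\p}=P_{2,\p}$. Suppose that $\rho_{1,\lambda}\not\simeq\rho_{2,\lambda}$ for some $\lambda$. Both have dimension $n/2$. By Proposition \ref{Prop-Rajan}, the primes with $\omega_h(\p)\geq1$ have lower density at least $2/n^2$. Hence
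\[
\overline\omega_h\geq2/n^2.
\]

Put $T=R\log\log\NN$, so that $T\geq\max(2,n)$, and take $x=T^{Cn}(\log\NN)^\kappa$. Then $z(x)=T^{Cn(1-\theta)}$ and $\log x\leq(C+\kappa)T^2$. As $5n+1\leq6n$, we get
\[
\mathcal E(x)\leq(C+\kappa)^5\,T^{\,21-C(1-\theta)^2/6}.
\]
So if $C$ is large enough in terms of $\theta$, Theorem \ref{Thm2} gives $|\Omega(x)-\overline\omega_h|\leq T^{-2}\leq n^{-2}$. Then $\Omega(x)>0$, which means that $P_{1,\p}\neq P_{2,\p}$ for some good $\p$ with $\Nm\p\leq x$. This contradicts the hypothesis.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor-isogeny}]
By Faltings' isogeny theorem \cite{Fal}, the rational Tate modules of $A_1$ and $A_2$ are semisimple and not isomorphic. Apply Theorem \ref{Thm1} with $E=\Q$, $w=1$ and $n=4g$, so that $R=4g\log16\leq(2g)^4$. Isogenous reductions have the same Frobenius polynomial, so we may take $C'=16C$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor-saving}]
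For (a), let $h'$ and $h''$ be the indicator functions of the conditions $m_1\geq1$ and $m_1\geq2$. The integer $e(\p)=\omega_{h'}(\p)-1+\omega_{h''}(\p)$ is nonnegative, and it vanishes exactly when $P_{1,\p}$ is irreducible. The functions $\omega_{h'}$ and $\omega_{h''}$ are bounded, so the hypothesis gives $\overline\omega_{h'}=1$ and $\overline\omega_{h''}=0$. By Theorem \ref{Thm2} and \eqref{eq-mass},
\[
\sum_{\Nm\p\leq x}e(\p)\log\Nm\p\ll x\,\mathcal E(x),
\]
which proves (a). For (b), let $h$ be the indicator function of the condition $m_1m_2\neq0$. Then $\omega_h(\p)$ counts the common irreducible factors, the hypothesis gives $\overline\omega_h=0$, and we conclude in the same way.
\end{proof}

\appendix

\section{The limit of Chebotarev estimates}\label{App}

The Riemann hypothesis and Artin's conjecture for an extension with group $G$ give, for each nontrivial irreducible character $\chi$ of $G$, a bound for $|\mu_x(\chi)|$ of the shape $\chi(1)x^{-1/2}$ times logarithmic factors; see \cite{MMS,Bel}. The following example shows that such bounds cannot separate two representations until $x$ is exponentially large in their dimension.

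\begin{Prop}
Let $\ell$ be odd, let $g\geq2$, and let $G=\Sp_{2g}(\F_\ell)\times\Sp_{2g}(\F_\ell)$. There is an element $\tau\in\Sp_{2g}(\F_\ell)$ such that $|\chi(\tau,\tau)|\leq3\ell^{-g/2}\chi(1)$ for every nontrivial irreducible character $\chi$ of $G$.
\end{Prop}

\begin{proof}
Let $\tau$ generate a cyclic maximal torus of order $\ell^g+1$. It acts irreducibly on $\F_\ell^{2g}$, and its centralizer in $\Sp_{2g}(\F_\ell)$ is this torus. By the orthogonality relations, $|\psi(\tau)|^2\leq\ell^g+1$ for every irreducible character $\psi$ of $\Sp_{2g}(\F_\ell)$. If $\psi$ is nontrivial, then $\psi(1)\geq(\ell^g-1)/2$ by \cite{LS}. Since $\ell^g\geq9$, this gives $|\psi(\tau)|\leq3\ell^{-g/2}\psi(1)$. Finally, $\chi$ is a product of two such characters, of which at least one is nontrivial.
\end{proof}

So for $x\leq\ell^g$, the estimates above are consistent with all Frobenius elements of norm at most $x$ being conjugate to $(\tau,\tau)$, whose two components have the same characteristic polynomial. This is a statement about the method. It is not a lower bound for the least separating prime.

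\end{document}
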